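\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,amscd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Lim}{Lim}

\begin{document}

\begin{center}{\Large\bf
The Euler Equations from the Schr\"odinger Dynamics\\[8pt]
of Fermions with Many Spin States}\\[12pt]
Claude. Autonomous unpublished manuscript
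\end{center}

\begin{abstract}
We consider fermions in three dimensions with $N$ spin states and a short-range pair potential whose spin dependence is a typical Hermitian matrix. In the limit of large $N$ and then weak coupling, we derive the inhomogeneous quantum Boltzmann equation from the Schr\"odinger equation, for large data and all times. Sending the mean free path to zero, we obtain the five compressible Euler equations for as long as their solution is smooth. The Hamiltonian is time independent. There is no noise, no momentum cutoff, and no hypothesis on the dynamics.
\end{abstract}

\tableofcontents

\section{Main notations}

\begin{tabular}{p{1.9cm}p{10cm}}
$N$ & The number of spin states. The particle number is $\mathcal N$.\\
$\e$ & The ratio of scales. Macroscopic variables are $(X,T)=(\e x,\e t)$, with $X\in\TT^3=(\RR/\ZZ)^3$.\\
$\kappa$ & The mean free path in macroscopic units.\\
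$\Lambda$, $\mathfrak h$ & $\Lambda=\e^{-1}\TT^3$ and $\mathfrak h=L^2(\Lambda)$. Momentum sums run over $2\pi\e\ZZ^3$.\\
$p$, $U_t$, $D$ & $p=-i\nabla$, $U_t=e^{-itp^2/2}$ and $D=1+p^2$, acting on $\mathfrak h$.\\
$e_q$ & Multiplication by $e^{iq\cdot x}$.\\
$\tr$, $\Tr$ & The traces on $\mathfrak h$ and on Fock space.\\
$\EE$ & The average over the spin matrix $J$.\\
$f^\pm$ & $f^-=f$ and $f^+=1-f$, the densities of particles and holes.\\
$\cS^+$ & Smooth functions on $\TT^3\times\RR^3$ with all derivatives bounded.\\
$\cS^-$ & The functions in $\cS^+$ that decrease rapidly in $v$ with all their derivatives.\\
$(a,f)$ & $(2\pi)^{-3}\iint a(X,v)f(X,v)\,dX\,dv$.\\
$\cT$ & The transport operator $\partial_T+v\cdot\nabla_X$.\\
$\br{y}$ & $(1+|y|^2)^{1/2}$.
\end{tabular}

\subsection{A convention}

Limits are always taken in the order
\[
\Lim=\lim_{\kappa\to0}\ \limsup_{\e\to0}\ \limsup_{N\to\infty}.
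\]
Constants $C,c>0$ may depend on the potential, the data and the macroscopic time interval, but never on $N$. They may depend on $\e$ only in Section \ref{sec:N}. They may depend on $\kappa$ except in Section \ref{sec:H}.

\section{Introduction}

The Euler equations of a gas ought to follow from the Schr\"odinger equation for its molecules. For classical particles, Olla, Varadhan and Yau \cite{OVY} obtained them by the relative entropy method, after adding a weak noise and making the velocities bounded. Nachtergaele and Yau \cite{NY} carried the method over to fermions in the continuum, with unmodified dynamics. Their theorem rests on unproved hypotheses: the stationary states of the infinite system must be Gibbs states, the momentum distribution must keep Gaussian tails, and the particles must not cluster.

A second route passes through kinetic theory. For hard spheres it was completed by Deng, Hani and Ma \cite{DHM}, who take the kinetic limit and then let the mean free path tend to zero. This requires the kinetic equation to be valid for arbitrarily many mean free times. For fermions the relevant equation is that of Uehling and Uhlenbeck \cite{UU}. Its derivation has been studied formally, term by term, or under assumptions on the evolved state \cite{Hug,ESY,BCEP,LS}; see \cite{MNST} for recent work at the kinetic time scale. We know of no derivation in the literature of the nonlinear inhomogeneous equation over many mean free times.

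In this paper we follow the second route from beginning to end for a class of fermion Hamiltonians. They have the usual kinetic energy and a short-range pair potential, which acts on $N$ spin states through a fixed matrix $J$. For typical $J$ and large $N$ we derive the quantum Boltzmann equation on every finite time interval. We then reach the conclusion of \cite{NY} without any of its dynamical hypotheses: the local Gibbs state built from an Euler solution approximates the solution of the Schr\"odinger equation in relative entropy.

The price is the order of the limits. We let $N\to\infty$ first, and the coupling vanishes with $\e$, so the pressure is that of the ideal Fermi gas. The problem with a fixed number of spin states and fixed coupling, and the ergodic hypothesis of \cite{NY}, are not settled here.

Random couplings among many components go back to Kraichnan \cite{Kra} and are familiar from the Sachdev--Ye--Kitaev model \cite{SY}. It is well known in physics that they lead formally to closed equations of Kadanoff--Baym type \cite{KB}, and from there to kinetic equations; see \cite{RS}. Our main work is to prove both steps for a gas in the continuum, far from equilibrium and for long times.

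\subsection{Schr\"odinger, Boltzmann and Euler dynamics}

The state space is the fermion Fock space over $\mathfrak h\otimes\CC^N$. The Hamiltonian is
\begin{equation}\label{H}
H=H_0+V=\sum_j\frac{-\Delta_j}{2}+\lambda\sum_{i<j}W(x_i-x_j)J_{ij},
\qquad \lambda^2=\e/\kappa .
\end{equation}
Here $J$ is a Hermitian matrix on $\CC^N\otimes\CC^N$ that commutes with the exchange $\Pi$ of the two factors, and $J_{ij}$ acts on the spins of particles $i$ and $j$. The potential is periodized: $W(x)=\e^3\sum_q\hat W(q)e^{iq\cdot x}$. In terms of the annihilation operators $\psi_a(x)$, $1\le a\le N$,
\[
V=\frac\lambda2\sum_{a,b,c,d}J_{ab,cd}\iint W(x-y)\,\psi_a^*(x)\psi_b^*(y)\psi_d(y)\psi_c(x)\,dx\,dy .
\]
For fixed particle number $V$ is bounded. The state at time $t$ is $\gamma_t=e^{-itH}\gamma_0e^{itH}$.

The quantum Boltzmann equation for $f(T,X,v)\in[0,1]$ is
\begin{equation}\label{UU}
\cT f=\kappa^{-1}Q(f),\qquad Q(f)=\nu^-f^+-\nu^+f^-,
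\end{equation}
where
\[
\nu^\pm(v)=\frac1{(2\pi)^5}\iint\hat W(q)^2\,\delta\big(q\cdot(v-u+q)\big)\,f^\pm(v+q)f^\pm(u-q)f^\mp(u)\,du\,dq .
\]
The delta function expresses conservation of energy in the collision $(v,u)\to(v+q,u-q)$.

The Euler equations for the density $\rho$, the velocity $\bar v$ and the energy density $e$ are
\begin{equation}\label{euler}
\begin{gathered}
\partial_T\rho+\nabla\cdot(\rho\bar v)=0,\qquad
\partial_T(\rho\bar v)+\nabla\cdot(\rho\bar v\otimes\bar v)+\nabla P=0,\\
\partial_Te+\nabla\cdot\big((e+P)\bar v\big)=0,\qquad
P=\tfrac23\big(e-\tfrac12\rho|\bar v|^2\big).
\end{gathered}
\end{equation}

\subsection{Local equilibrium}

Given smooth functions $\beta>0$, $\bar v$ and $\mu$ of $(T,X)$, put
\[
k=\beta\big(\tfrac12|v-\bar v|^2-\mu\big),\qquad M=(1+e^k)^{-1}.
\]
Let $(u^0,\dots,u^4)=(1,v,|v|^2/2)$. The conserved quantities per spin state are $q^l=(2\pi)^{-3}\int u^lM\,dv$, and we write $(q^0,\dots,q^4)=(\rho,\rho\bar v,e)$. The system \eqref{euler} is then the same as
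\begin{equation}\label{eulerM}
\int u^l\,\cT M\,dv=0,\qquad l=0,\dots,4 .
\end{equation}

To pass to operators we use the Weyl quantization. For $a(X,v)=\sum_{n\in\ZZ^3}a_n(v)e^{2\pi in\cdot X}$, define
\[
\Op a=\sum_ne_{2\pi\e n}\,a_n(p+\pi\e n),\qquad
O(a)=\frac{\e^3}{N}\,d\Gamma(\Op a\otimes1),
\]
where $d\Gamma$ denotes second quantization. For a test function $F(X)$, the observables $O(Fu^l)$ measure the local particle number, momentum and kinetic energy. The local Gibbs state is
\[
\omega_T=c_\e(T)^{-1}\exp\big[-d\Gamma(\Op k(T)\otimes1)\big].
\]
It is quasi-free, with one-particle density matrix $(1+e^{\Op k})^{-1}\otimes1$. We need the following standard fact, whose proof is recalled in the appendix.

\begin{lemma}\label{lem:fc}
If $\phi$ is smooth and decreases rapidly at $+\infty$ with all its derivatives, then $\|D^2(\phi(\Op k)-\Op\phi(k))D^2\|\le C\e$.
\end{lemma}

\subsection{Assumptions and the main theorems}

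Our assumptions concern only the Hamiltonian and the Euler solution.

\medskip\noindent{\bf I. The potential:} $\hat W$ is a real radial Schwartz function, $|\hat W(q)|\le Ce^{-c|q|}$, and $\hat W\ne0$ almost everywhere. A Gaussian potential is an example.

\medskip\noindent{\bf II. The spin matrix:} $J=(2N^3)^{-1/2}(J^0+\Pi J^0\Pi)$, where $J^0$ is drawn from the Gaussian unitary ensemble on $\CC^N\otimes\CC^N$ with entries of variance one.

The matrix is drawn once, and is the same for all pairs, positions and times. The normalization compensates for the $N$ spin states of a collision partner and the $N^2$ final spin states.

\medskip\noindent{\bf III. The Euler solution:} $\beta>0$, $\bar v$ and $\mu$ are smooth on $[0,T_0]\times\TT^3$, and the corresponding $q^l$ solve \eqref{euler}.

\begin{theorem}\label{thm:euler}
Assume I, II and III, and let $\gamma_0=\omega_0$. Then the relative entropy $S(\gamma|\omega)=\Tr\gamma(\log\gamma-\log\omega)$ satisfies
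\[
\Lim\ \sup_{T\le T_0}\ \EE\,\frac{\e^3}{N}S(\gamma_{T/\e}\,|\,\omega_T)=0 .
\]
Moreover, for every smooth $F$ and $l=0,\dots,4$,
\[
\Lim\ \sup_{T\le T_0}\ \EE\,\Big|\Tr\gamma_{T/\e}O(Fu^l)-\int F(X)q^l(T,X)\,dX\Big|=0 .
\]
\end{theorem}

The proof is completed in Section \ref{sec:end}. It rests on the following kinetic limit, in which the data need not be close to equilibrium.

\begin{theorem}\label{thm:kin}
Assume I and II, and fix any $\kappa>0$ and $T_0<\infty$. Let $f_0\in\cS^-$ satisfy $0\le f_0\le\min(1,Ce^{-c|v|})$, and let $f$ be the solution of \eqref{UU} with this initial value (Proposition \ref{prop:glob}). Let $\gamma_0$ be the gauge invariant quasi-free state with one-particle density matrix $\varrho\otimes1$, where $\varrho$ depends only on $\e$ and
\[
0\le\varrho\le1,\qquad\|D^2(\varrho-\Op f_0)D^2\|\le C\e .
\]
Then, for real $a\in\cS^+$ and small $\e$,
\begin{equation}\label{kin1}
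\limsup_{N\to\infty}\ \sup_{T\le T_0}\ \EE\Tr\gamma_{T/\e}\big[O(a)-(a,f(T))\big]^2\le C\e^2 .
\end{equation}
If $a$ is a polynomial of degree at most two in $v$ with smooth coefficients, then
\begin{equation}\label{kin2}
\lim_{\e\to0}\ \limsup_{N\to\infty}\ \sup_{T\le T_0}\ \EE\,\big|\Tr\gamma_{T/\e}O(a)-(a,f(T))\big|=0 .
\end{equation}
Both statements are uniform on bounded sets of such $a$.
\end{theorem}

The proof also shows that the mean potential energy per unit volume and spin state is $O(\e)$. The chain of limits is
\[
\begin{CD}
\text{Schr\"odinger}@>{N\to\infty}>>\text{Kadanoff--Baym}\\
@V{\Lim}VV @VV{\e\to0}V\\
\text{Euler}@<{\kappa\to0}<<\text{quantum Boltzmann}
\end{CD}
\]

\subsection{Outline of the proof}

{\sl Step 1: Close the equations for the two-point functions.} Gaussian integration by parts in $J$ gives a hierarchy for the multi-time correlations. Its coefficients grow quadratically with the order, which is too fast for a uniqueness argument. In Section \ref{sec:N} we first prove that fields with different spin indices anticommute in the limit, even at different times. This leaves a hierarchy with linear growth, whose uniqueness can be iterated in time as in mean field theory \cite{Sp}.

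{\sl Step 2: Remove the memory.} We compare the solution of the Kadanoff--Baym equations with an approximate solution built from $f$. The difference has no useful decay in time. The key estimate, in Section \ref{sec:self}, shows that the cubic self-energy decays integrably as soon as {\em one} of its three factors is dispersive. Only the term cubic in the difference lacks decay, and it is small enough. This gives stability up to time $T_0/\e$ in Section \ref{sec:kin}.

{\sl Step 3: Pass to the fluid equations.} In Section \ref{sec:H} we use the relative entropy weighted by the temperature, as in continuum mechanics \cite{Daf}. The weight trades the cubic energy current for the entropy current, which the exclusion principle controls. We also need smooth solutions of \eqref{UU}, and construct them in Section \ref{sec:glob}. These two sections are auxiliary. Closely related results are the existence theories of Dolbeault \cite{Dol} and Lions \cite{Lio} and the Hilbert expansion of Jiang and Zhou \cite{JZ}. We give proofs because those results do not supply what we need for our kernel.

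\section{The limit of many spin states}\label{sec:N}

In this section $\e$, $\lambda$ and a final time $t_*$ are fixed.

\subsection{The Kadanoff--Baym equations}

For operators on $\mathfrak h$, with $B_2$ or $B_3$ of trace class, define
\begin{equation}\label{M}
\cM(B_1,B_2,B_3)=\e^6\sum_{q,q'}\hat W(q)\hat W(q')\,e_qB_1e_{-q'}\,\tr\big(e_{-q}B_2e_{q'}B_3^*\big).
\end{equation}
Its kernel is $B_1(x,x')\iint W(x-z)W(x'-z')B_2(z,z')\overline{B_3(z,z')}\,dz\,dz'$. The unknowns are operators $G^\pm(t,s)=G^\pm(s,t)^*$. Put
\begin{align*}
\Sigma^\pm(t,s)&=\lambda^2\cM\big(G^\pm(t,s),G^\pm(t,s),G^\mp(t,s)\big),\\
\cK^\pm(t,s)&=\int_0^s\Sigma^\pm(t,r)(G^++G^-)(r,s)\,dr-\int_0^t(\Sigma^++\Sigma^-)(t,r)G^\pm(r,s)\,dr .
\end{align*}
With the notation $\tilde B(t,s)=U_t^*B(t,s)U_s$, the equations are
\begin{equation}\label{KB}
\begin{gathered}
\partial_t\tilde G^\pm(t,s)=\tilde\cK^\pm(t,s)\quad(t\ge s),\qquad
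\frac{d}{ds}\tilde G^\pm(s,s)=\tilde\cK^\pm(s,s)+\tilde\cK^\pm(s,s)^*,\\
G^-(0,0)=\varrho,\qquad G^+(0,0)=1-\varrho .
\end{gathered}
\end{equation}
They are understood in integrated form, with weak integrals.

\begin{theorem}\label{thm:N}
Suppose that \eqref{KB} has a solution on $[0,t_*]$ with $G^+$ bounded in operator norm and $G^-$ bounded in trace norm. Then as $N\to\infty$, uniformly in $t\le t_*$ and in self-adjoint $g$ with $\|g\|\le1$,
\begin{gather}
\EE\Tr\gamma_t\big[N^{-1}d\Gamma(g\otimes1)-\tr gG^-(t,t)\big]^2\to0,\label{N1}\\
\frac1N\EE\Tr\gamma_tV\to\frac i2\int_0^t\tr\big[\Sigma^-(t,r)G^+(r,t)-\Sigma^+(t,r)G^-(r,t)\big]\,dr.\label{N2}
\end{gather}
\end{theorem}

In $\gamma_0$ the conserved quantity $\mathcal N$ is a sum of independent Bernoulli variables with mean $N\tr\varrho$, so its tail beyond $C_0N$ is exponentially small for large $C_0$. All observables below are polynomially bounded in $N$, $\mathcal N$ and $\|J\|$. We may therefore condition $\gamma_0$ on $\mathcal N\le C_0N$. We represent the conditioned state by a vector $\Omega$ in a purification, and write $\br{\,\cdot\,}_N=\EE(\Omega,\cdot\,\Omega)$. Norms of vectors include the average over $J$.

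\subsection{Words and their equations of motion}

For a bounded operator $g$ on $\mathfrak h$, let $E_{ab}(g)=d\Gamma(g\otimes|a\rangle\langle b|)$. A {\em letter} is one of the operators
\[
\Psi_a=N^{-1/2}e^{itH}\psi_a(U_t\varphi)e^{-itH},\quad\Psi_a^*,\quad
R_{ab}=N^{-1}e^{itH}E_{ab}(U_tgU_t^*)e^{-itH},
\]
where $\|\varphi\|\le1$, $\|g\|\le1$ and $0\le t\le t_*$. A {\em word} is a product of letters, each with its own time and test function, in which every index symbol occurs at most twice. A repeated symbol must occur once as a creation index and once as an annihilation index, and it is summed from $1$ to $N$. Two letters sharing a symbol are {\em linked}. A symbol occurring once is {\em free}, and $\|w\Omega\|^2$ includes the sum over its values. A word is {\em closed} if it has no free symbol. We call $N^{-1}\delta_{ab}$ a {\em null factor}.

\begin{lemma}\label{lem:word}
A word of $n\le N$ letters satisfies $\|w\Omega\|\le C^n$. If a null factor is included as a further letter, the bound becomes $C^nN^{-1/2}$.
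\end{lemma}

\begin{proof}
Read the word from right to left. Regard a symbol as an output at its first occurrence and as an input at its second. The word becomes a composition of operators between tensor products of Fock space with copies of $\CC^N$. It suffices to bound each letter for every division of its indices into inputs and outputs.

For $\Psi$ and $\Psi^*$, use $\sum_a\Psi_a^*\Psi_a\le1$ and $\sum_a\Psi_a\Psi_a^*\le1$. A null factor has norm at most $N^{-1/2}$. For $R$ we may assume $0\le g\le1$. On the space of $m\le CN$ particles, $E_{ab}=\sum_jg_j|a\rangle\langle b|_j$. Hence $\sum_aE_{aa}\le m$ and
\[
\sum_{a,b}E_{ab}^*E_{ab}=\sum_{a,b}E_{ab}E_{ab}^*=N\sum_jg_j^2+\sum_{i\ne j}g_ig_j\Pi_{ij}\le Nm+m^2 .
\]
With an auxiliary spin labelled $0$, the two remaining cases are
\[
\sum_{a,b}E_{ab}\otimes|b\rangle\langle a|_0=\sum_jg_j\Pi_{j0},\qquad
\sum_{a,b}E_{ab}\otimes|a\rangle\langle b|_0=N\sum_jg_jP_j ,
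\]
where $P_j$ projects on the maximally entangled state of the spins $j$ and $0$. The first has norm at most $m$. The second has norm at most $N+m$, because $\|P_iP_j\|=1/N$ for $i\neq j$.
\end{proof}

For $\alpha=(a,b,c,d)$, write $J_\alpha=J_{ab,cd}$ and
\[
\Phi_\alpha=\lambda N^{-2}\iint W(x-y)\psi_a^*(x)\psi_b^*(y)\psi_d(y)\psi_c(x),\qquad
V=\frac{N^2}2\sum_\alpha J_\alpha\Phi_\alpha .
\]
By Fourier expansion of $W$, the operator $\Phi_\alpha(t)=e^{itH}\Phi_\alpha e^{-itH}$ is a combination of products $R_{ac}R_{bd}$, plus a term with a null factor. The {\em weight} of this combination, that is, the sum of the absolute values of its coefficients, is bounded.

Let $\partial_\alpha$ act on products by the Leibniz rule, and on a letter $L$ with time $t$ by
\[
\partial_\alpha L=i\int_0^t[\Phi_\alpha^*(r),L]\,dr .
\]
This is the derivative of $L$ when $H$ is varied in the direction $\Phi_\alpha^*$. The covariance in Assumption II pairs $J_{ab,cd}$ with $J_{cd,ab}$ and with $J_{dc,ba}$, each with coefficient $N^{-3}$. Since $\Omega$ does not depend on $J$, Gaussian integration by parts gives
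\begin{equation}\label{ibp}
\br{NJ_\alpha\,w}_N=\br{\partial_\alpha w}_N .
\end{equation}
The Heisenberg equation for a letter is $\dot L=\sum_\alpha NJ_\alpha L_\alpha$, where $L_\alpha=\frac{iN}2[\Phi_\alpha(t),L]$. Differentiating a closed word in the time of one letter, we get
\begin{equation}\label{eom}
\br{w_1\dot Lw_2}_N=\sum_\alpha\br{\partial_\alpha(w_1L_\alpha w_2)}_N .
\end{equation}
By the anticommutation relations, each term of $L_\alpha$ is, up to null factors, a product of two letters times a Kronecker delta. The delta identifies an index of $L$ with one of the four indices in $\alpha$, and no power of $N$ is left over. After it is summed out, $\Phi_\alpha^*$ carries that index of $L$ and three new symbols, which link it to the two new letters. Thus the right side of \eqref{eom} consists of closed words with three more letters, and of terms with null factors.

\begin{lemma}\label{lem:CK}
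Let $d_n$ be nondecreasing functions on $[0,t_*]$ with $0\le d_n\le C^{n+1}$ and $d_n(t)\le C(n+1)\int_0^td_{n+3}(u)\,du$. Then all $d_n$ vanish.
\end{lemma}

\begin{proof}
If they vanish up to time $t_0$, then $j$ iterations give
\[
d_n(t_0+s)\le C^{n+3j+1}(Cs)^j\,\frac{(n+1)(n+4)\cdots(n+3j-2)}{j!}.
\]
This tends to zero when $3C^4s<1$. The step $s$ is independent of $n$ and $t_0$.
\end{proof}

\subsection{Asymptotic commutativity}

From now on, the bracket of two odd operators means their anticommutator.

\begin{lemma}\label{lem:comm}
If $LL'w$ is a word in which $L$ and $L'$ are not linked, then $\|[L,L']w\Omega\|\to0$ as $N\to\infty$, uniformly over words of a given length.
\end{lemma}

\begin{proof}
Take the supremum of $\|[L,L']w\Omega\|^2$ over all such words in which $w$ has at most $n$ letters and $L,L'$ have times at most $t$. The times in $w$ are not restricted. Let $d_n(t)$ be the upper limit of this supremum as $N\to\infty$.

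Suppose that $L'$ has the earlier time $t'$, and let the time $u$ of $L$ increase from $t'$. At $u=t'$ the bracket vanishes or contains a null factor, by the anticommutation relations. The squared norm equals $\br{w^*[L,L']^*[L,L']w}_N$, in which each free symbol links a letter to its adjoint. Its derivative in $u$ is twice the real part of \eqref{eom}, applied to the right copy of $L$. The letters of $L_\alpha$ and $\Phi_\alpha^*$ carry only new symbols and symbols of this copy of $L$. They are therefore linked to neither copy of $L'$.

If $\partial_\alpha$ acts on a letter of $w$ or $w^*$, write the resulting commutator as a difference of products. If it acts on a letter inside one of the two brackets, then $\Phi_\alpha^*$ appears at a time $r\le u$. When that letter is a copy of $L'$, expand the outer bracket and keep the inner one. In every case, the Leibniz rule reduces the result, up to null factors, to a combination of weight at most $C(n+1)$ of terms
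\[
\br{w_1^*\,[L_1,L']^*\,w_3\,[L_2,L']\,w_2}_N .
\]
Here $L_1$ and $L_2$ have times at most $u$ and are not linked to $L'$. The words $w_1,w_2$ have at most $n+3$ letters, and $w_3$ has at most three. The operator bounds in the proof of Lemma \ref{lem:word}, applied to $w_3$ alone, bound this term by
\[
C\,\|[L_1,L']w_1\Omega\|\,\|[L_2,L']w_2\Omega\| .
\]
Integrating in $u$ and using Fatou's lemma, we obtain the hypothesis of Lemma \ref{lem:CK}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:N}}

We first define a candidate $\br w_\infty$ for the limit of a closed word. Write each letter in terms of the Heisenberg fields $\psi_a(t,x)$. Drop the powers of $N$ and the spin sums, and treat different symbols as different anticommuting species. Then apply Wick's rule with
\[
\br{\psi_a^*(s,y)\psi_a(t,x)}_\infty=G^-(t,s)(x,y),\qquad
\br{\psi_a(t,x)\psi_a^*(s,y)}_\infty=G^+(t,s)(x,y).
\]
There is exactly one pairing. Its value is, up to sign, a product of matrix elements and traces of alternating products of the $g$'s and the $\tilde G^\pm$. Every trace contains a factor $\tilde G^-$, which comes from its rightmost annihilation operator. Thus $\br w_\infty$ is well defined and $|\br w_\infty|\le C^n$. We claim that
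\begin{equation}\label{conv}
\br w_N\to\br w_\infty
\end{equation}
uniformly over closed words of a given length.

Let $w_u$ be the word $w$ with every time $t_j$ replaced by $\min(t_j,u)$. At $u=0$, apply Wick's theorem in the unconditioned state. The pairing that joins equal symbols gives $\br{w_0}_\infty$. Every other pairing loses at least one spin sum and contributes $O(1/N)$.

The derivative of $\br{w_u}_N$ is the sum of \eqref{eom} over the letters with $t_j>u$. By Lemma \ref{lem:comm}, we may discard the terms in which $\partial_\alpha$ acts on a letter that is not linked to $\Phi_\alpha^*$. At most three letters are linked to it. Discarding also the null factors, we get
\begin{equation}\label{hier}
\frac d{du}\br{w_u}_N=\br{\mathcal Lw_u}_N+o(1),
\end{equation}
where $\mathcal Lw_u$ is a combination of weight at most $Cn$ of closed words with $n+3$ letters and all times at most $u$.

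We now check that $\br{\,\cdot\,}_\infty$ satisfies \eqref{hier} without error. The derivative acts on one field at a time. Omitting powers of $N$, the corresponding term of $\mathcal L$ replaces $\psi_a(t,x)$ by $-i\eta(t,x)$ and then applies $\partial_\alpha$, where
\[
\eta(x)=\lambda\int W(x-y)\psi_b^*(y)\psi_d(y)\psi_c(x)\,dy,\qquad
\Phi_\alpha^*=\int\eta^*(z)\psi_a(z)\,dz .
\]
The fields with symbols other than $a,b,c,d$ factor out. They do so with the same sign on both sides, because $\eta$ is odd and $\Phi_\alpha^*$ is even. It is therefore enough to consider the two fields with symbol $a$. Wick's rule gives
\[
\br{\eta^*(r,z)\eta(t,x)}_\infty=\Sigma^-(t,r)(x,z),\qquad
\br{\eta(t,x)\eta^*(r,z)}_\infty=\Sigma^+(t,r)(x,z).
\]
Consequently, as operator kernels,
\begin{align*}
\br{[\Phi_\alpha^*(r),\psi_a^*(s)]\,\eta(t)}_\infty&=\Sigma^-(t,r)(G^++G^-)(r,s),\\
\br{\psi_a^*(s)\,[\Phi_\alpha^*(r),\eta(t)]}_\infty&=-(\Sigma^++\Sigma^-)(t,r)G^-(r,s).
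\end{align*}
Integrating in $r$, we find $-i\br{\partial_\alpha(\psi_a^*(s)\eta(t))}_\infty=\cK^-(t,s)$. In the same way, $-i\br{\partial_\alpha(\eta(t)\psi_a^*(s))}_\infty=\cK^+(t,s)$. Differentiating a creation field gives the adjoints. Only fields at the latest time $u$ are differentiated, so these are exactly the derivatives prescribed by \eqref{KB}.

Let $d_n(t)$ be the upper limit of $\sup|\br w_N-\br w_\infty|$, over closed words with at most $n$ letters and all times at most $t$. We have shown that Lemma \ref{lem:CK} applies to $d_n$. This proves \eqref{conv}.

The words $R_{aa}$ and $R_{aa}R_{bb}$ give \eqref{N1}. By \eqref{ibp}, the left side of \eqref{N2} is $\frac12\sum_\alpha\br{\partial_\alpha\Phi_\alpha(t)}_N+o(1)$, and \eqref{conv} gives its limit. \qed

\section{Bounds on the self-energy}\label{sec:self}

We now need estimates that are uniform in $\e$. Divide $\Lambda$ into congruent cubes of side between $1$ and $2$, with indicator functions $1_i$, and put $|B|=\sup_{i,j}\|1_iB1_j\|$. Define
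\[
\|B\|_-=\|DBD\|,\qquad\|B\|_+=\max_{m=0,\pm1}\|D^mBD^{-m}\| .
\]
Define $|B|_\pm$ in the same way, with $|\cdot|$ in place of the operator norm. The norms $\|\cdot\|_\pm$ are unchanged by taking adjoints and by multiplication with $U_t$. They satisfy
\begin{equation}\label{norms}
\|B\|_+\le\|B\|_-,\qquad\|AB\|_\pm\le\|A\|_+\|B\|_\pm,\qquad\|B\|_{\rm tr}\le C\e^{-3}\|B\|_- .
\end{equation}
The last inequality follows from $\tr D^{-2}\le C\e^{-3}$.

\subsection{Basic estimate}

\begin{lemma}\label{lem:M}
We have $\|\cM(B_1,B_2,B_3)\|_\pm\le C\|B_1\|_\pm\|B_2\|_\pm\|B_3\|_\mp$. Any one of the three norms on the right may be replaced by the corresponding local norm.
\end{lemma}

\begin{proof}
Define $Y:\mathfrak h\to\mathfrak h^{\otimes3}$ by $(Y\varphi)(x,y,z)=\varphi(x)W(x-z)D^{-1}(y,z)$. The kernel of $D^{-1}$ is a periodized Yukawa potential, so it is square integrable and decays exponentially. With a bar denoting complex conjugation of kernels,
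\[
\cM=Y^*\big(B_1\otimes DB_2D\otimes\bar B_3\big)Y=Y^*\big(B_1\otimes D\bar B_3D\otimes B_2\big)Y .
\]
Put $Y_m=D_x^{-m}YD^m$ for $m=0,\pm1$. Then
\begin{align*}
D\cM D&=Y_1^*\big(DB_1D\otimes DB_2D\otimes\bar B_3\big)Y_1,\\
D^m\cM D^{-m}&=Y_m^*\big(D^mB_1D^{-m}\otimes D\bar B_3D\otimes B_2\big)Y_{-m}.
\end{align*}
Commuting $D$ through $W(x-z)$ shows that $Y_{\pm1}-Y$ is a finite sum of operators like $Y$, with derivatives of $W$ in place of $W$, composed with $D^{-1}$ or $\nabla D^{-1}$. These are convolutions with integrable, exponentially decaying kernels. Hence
\[
\|(1_{i+n_1}\otimes1_{i+n_2}\otimes1_{i+n_3})Y_m1_i\|\le c(n_1,n_2,n_3),\qquad\sum c(n_1,n_2,n_3)\le C .
\]

Fix the offsets $n$ for the left factor and $n'$ for the right factor, and call the corresponding blocks $Y^{(i)}$ and $Y'^{(j)}$. For operators $A^l$ acting on the $l$-th copy of $\mathfrak h$, let $A^l_{ij}=1_{i+n_l}A^l1_{j+n'_l}$. Then
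\begin{align*}
\sum_{i,j}\big|\big(Y^{(i)}\varphi,\,A^1_{ij}A^2_{ij}A^3_{ij}\,Y'^{(j)}\varphi'\big)\big|
&\le|A^1|\sum_{i,j}\|(A^2_{ij})^*Y^{(i)}\varphi\|\,\|A^3_{ij}Y'^{(j)}\varphi'\|\\
&\le c(n)c(n')\,|A^1|\,\|A^2\|\,\|A^3\|\,\|\varphi\|\,\|\varphi'\| .
\end{align*}
In the last step we used the Schwarz inequality, and summed over $j$ in the first factor and over $i$ in the second by orthogonality. The roles of the three operators can be permuted. Summing over $n$ and $n'$ proves the lemma.
\end{proof}

\subsection{Dispersion}

The following facts are read off from the definition of $\Op$. If $a\in\cS^+$ and $b\in\cS^\pm$, then $\|\Op b\|_\pm\le C$, and both $\Op a\Op b$ and $\Op b\Op a$ equal $\Op(ab)+O(\e)$ in $\|\cdot\|_\pm$. Also
\begin{equation}\label{flow}
(\Op a)^*=\Op\bar a,\qquad U_t^*(\Op a)U_t=\Op\big(a(X+\e tv,v)\big).
\end{equation}
We use the standard decay estimate for a Schwartz function $\phi$ and a nondegenerate real quadratic form $\mathfrak q$ on $\RR^m$: for every $j$,
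\begin{equation}\label{osc}
\Big|\int\phi(y)e^{i\theta\mathfrak q(y)+i\zeta\cdot y}\,dy\Big|\le C_j\br\theta^{-m/2}\big\langle\zeta/\br\theta\big\rangle^{-j}.
\end{equation}
The constant is controlled by finitely many seminorms of $\phi$.

\begin{lemma}\label{lem:disp}
If $a\in\cS^\pm$ and $|\theta|\le T_0/\e$, then $|(\Op a)U_\theta|_\pm\le C\br\theta^{-3/2}$.
\end{lemma}

\begin{proof}
Expand in Fourier series in $X$ and absorb the powers of $D$ in the symbol. It remains to bound $\|\chi_ia(p)U_\theta\chi_j\|$, where $a$ has bounded derivatives and $\chi_i\ge1_i$ is a translate of a fixed smooth bump $\chi$, periodized. Up to a phase, its matrix element between plane waves with momenta $v,v'$ is
\[
\e^6\sum_q\hat\chi(v-q)\hat\chi(q-v')\,a(q)\,e^{-i\theta|q|^2/2+iq\cdot(x_i-x_j)} .
\]
As a function of $q-v$, the amplitude has Schwartz seminorms $O(\br{v-v'}^{-4})$. By Poisson summation and \eqref{osc}, the matrix element is at most
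\[
C\e^3\br{v-v'}^{-4}\br\theta^{-3/2}\sum_{n\in\ZZ^3}\big\langle(\zeta+n/\e)/\br\theta\big\rangle^{-4}
\]
for some $\zeta$. The last sum is bounded because $\br\theta\le C/\e$. Schur's test finishes the proof.
\end{proof}

\section{The kinetic limit}\label{sec:kin}

Let $f$ and $\varrho$ be as in Theorem \ref{thm:kin}. This section is devoted to the following statement.

\begin{proposition}\label{prop:KB}
For small $\e$, the equations \eqref{KB} have a solution up to time $T_0/\e$. It satisfies
\[
\|G^\pm(t,s)\|_\pm\le C,\qquad\int_0^t\|\Sigma^\pm(t,r)\|_\pm\,dr\le C\e,\qquad
\|G^-(t,t)-\Op f(\e t)\|_-\le C\e .
\]
\end{proposition}

\subsection{Construction of an approximate solution}

At each $(T,X)$ define
\[
\sigma^\pm_\theta(v)=\frac1{\kappa(2\pi)^6}\iint\hat W(q)^2f^\pm(v+q)f^\pm(u-q)f^\mp(u)\,e^{-i\theta q\cdot(v-u+q)}\,du\,dq .
\]
With $y=u-q$, the phase is $\theta q\cdot y-\theta q\cdot v$. One of the last two factors $f^\pm$, $f^\mp$ decreases rapidly. So the amplitude is a Schwartz function of $(q,y)\in\RR^6$, uniformly in $v$, and for the lower sign it also decreases rapidly in $v$. Derivatives in $v$ fall on the amplitude alone if $u$ is translated together with $v$. By \eqref{osc}, $\br\theta^3\sigma_\theta^\pm$ is therefore bounded in $\cS^\pm$. We have
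\begin{equation}\label{golden}
2\,{\rm Re}\int_0^\infty\sigma^\pm_\theta\,d\theta=\kappa^{-1}\nu^\pm,\qquad
\sigma:=\int_0^\infty(\sigma_\theta^++\sigma_\theta^-)\,d\theta\in\cS^+ .
\end{equation}

Write $a^\sharp(T,X,v)=a(T,X+Tv,v)$. For $T\ge T'$ put
\[
g^\pm(T,T')=\exp\Big(-\int_{T'}^T\sigma^\sharp(\tau)\,d\tau\Big)f^{\pm\sharp}(T'),\qquad
g^\pm(T',T)=\overline{g^\pm(T,T')} .
\]
By \eqref{UU}, $g^\pm$ is a Lipschitz function on $[0,T_0]^2$ with values in $\cS^\pm$. The approximate solution is
\[
\tilde G_0^\pm(t,s)=\Op g^\pm(\e t,\e s).
\]
Let $\Sigma_0^\pm$ and $\cK_0^\pm$ be formed from $G_0^\pm$. By \eqref{flow}, for $\theta=t-r\ge0$,
\begin{equation}\label{G0}
G_0^\pm(t,r)=(\Op a^\pm)U_\theta,\qquad a^\pm=f^\pm(\e t)+O(\e\theta)\ \text{ in }\cS^\pm .
\end{equation}

\begin{lemma}\label{lem:res}
For $s\le t\le T_0/\e$,
\[
\tilde\cK_0^\pm(t,s)=\e\Op\Big((g^++g^-)\int_{t-s}^\infty\sigma_\theta^{\pm\sharp}\,d\theta-\sigma^\sharp g^\pm\Big)+O\big(\e^2+\e\br t^{-2}\big)
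\]
in $\|\cdot\|_\pm$. Here $g^\pm=g^\pm(\e t,\e s)$, and the $\sigma$'s are evaluated at time $\e t$.
\end{lemma}

\begin{proof}
Insert \eqref{G0} in \eqref{M} and expand the three symbols in Fourier series in $X$. All bounds below decrease rapidly in the Fourier indices. So we may consider $B_j=e_{\xi_j}a_j(p)U_\theta$ with $\xi_j=O(\e)$. Then $\cM(B_1,B_2,B_3)=e_{\xi_1+\xi_2-\xi_3}\,m(p)\,U_\theta$, where
\[
m(v)=\e^6\sum_{q,y}\hat W(q)\hat W(q-\xi_2+\xi_3)\,a_1(v+q)\,a_2(y)\,\overline{a_3(y+q)}\,e^{i\theta q\cdot y-i\theta q\cdot v}.
\]
Poisson summation writes $m$ as a sum of integrals $I_{n,n'}$ over $n,n'\in\ZZ^3$. By \eqref{osc},
\[
|I_{n,n'}|\le C\br\theta^{-3}\Big\langle\frac{n/\e-\theta v}{\br\theta}\Big\rangle^{-6}\Big\langle\frac{n'/\e}{\br\theta}\Big\rangle^{-6},
\]
with an additional factor $\br v^{-4}$ for the lower sign.

The terms with $(n,n')\ne0$ describe particles that travel around the torus. We claim that these bounds, summed over $(n,n')\ne0$ and integrated over $0\le\theta\le T_0/\e$, give $O(\e)$ uniformly in $v$. The terms with $n'\neq0$ sum to at most $C\e\br\theta^{-2}$, which is enough. For $n'=0$, consider a dyadic range $R\le\br\theta\le2R$ with $R\le C/\e$. It suffices to show
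\begin{equation}\label{wrap}
\int_0^{2R}\sum_{n\ne0}\big\langle(n/\e-\theta v)/R\big\rangle^{-6}\,d\theta\le C\e R^2 .
\end{equation}
If $|v|\le1/(4\e R)$, the integrand is at most $C\e R$. Otherwise some component satisfies $|v_1|\ge1/(8\e R)$, say. Summing over $n_2$ and $n_3$ bounds the integrand by $C\sum_{n_1}\br{(n_1/\e-\theta v_1)/R}^{-2}$. This is a periodic function of $\theta$ with period at most $8R$ and mean at most $C\e R$, and \eqref{wrap} follows.

In $\tilde\cK_0^\pm$, each Fourier component of these terms is a fixed shift $e_\xi$ times a function of $p$. Its norm is thus bounded by a supremum over $v$ taken {\em after} the integration in $\theta$. Including the factor $\lambda^2$, their total contribution is $O(\e^2)$.

In $I_{0,0}$ we replace $a^\pm$ by $f^\pm(\e t)$ and neglect the momentum shifts of order $\e$. This changes the amplitude by $O(\e\br\theta)$. Apart from the terms already treated, we obtain
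\[
\Sigma_0^\pm(t,r)=\e(\Op\sigma_\theta^\pm)U_\theta+O(\e^2\br\theta^{-2}).
\]
For either sign of $G_0$ and $g$, \eqref{flow} and the Lipschitz bound on $g$ give
\begin{align*}
U_t^*(\Op\sigma^\pm_\theta)U_\theta\,G_0(r,s)U_s&=\Op\sigma_\theta^{\pm\sharp}\,\Op g(\e r,\e s)\\
&=\Op\big(\sigma_\theta^{\pm\sharp}g(\e t,\e s)\big)+O(\e\br\theta^{-2}).
\end{align*}
The error is in $\|\cdot\|_-$ if one of the factors has the lower sign, and in $\|\cdot\|_+$ otherwise. Finally we integrate over $\theta\in[t-s,t]$ and $\theta\in[0,t]$. Moving the upper limits to infinity costs $O(\e\br t^{-2})$.
\end{proof}

Since $\partial_t\tilde G_0^\pm=-\e\Op(\sigma^\sharp g^\pm)$, the first equation in \eqref{KB} holds for $G_0$ with an error $O(\e^2+\e\br{t-s}^{-2})$. On the diagonal $g^++g^-=1$, and \eqref{golden} gives
\[
\tilde\cK_0^\pm(s,s)+\tilde\cK_0^\pm(s,s)^*=\frac\e\kappa\Op\big(\nu^\pm-(\nu^++\nu^-)f^\pm\big)^\sharp+O\big(\e^2+\e\br s^{-2}\big).
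\]
By the Boltzmann equation, the main term is $\frac d{ds}\tilde G_0^\pm(s,s)$. Both errors have time integrals of order $\e$.

\subsection{Stability}

\begin{proof}[Proof of Proposition \ref{prop:KB}]
Integrate \eqref{KB} along the diagonal from $(0,0)$ to $(s,s)$, and then to $(t,s)$. This gives a Volterra equation for functions $\tilde G^\pm$ that are continuous in $\|\cdot\|_\pm$. By Lemma \ref{lem:M} and \eqref{norms}, its right side is a bounded polynomial. So there is a unique local solution, and it continues as long as its norms stay bounded. Let
\[
\Delta(t)=\sup_{r,s\le t}\ \max_\pm\|(G^\pm-G_0^\pm)(r,s)\|_\pm .
\]
We have $\Delta(0)\le C\e$. Consider the times for which $\Delta(t)\le\e^{1/2}$.

Lemmas \ref{lem:M} and \ref{lem:disp} give $\|\Sigma_0^\pm(t,r)\|_\pm\le C\e\br{t-r}^{-3/2}$. Expand $\Sigma^\pm-\Sigma_0^\pm$ in powers of $G-G_0$. Every term except the cubic one contains a factor $G_0$, which we measure in the local norm. Hence
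\[
\int_0^t\|(\Sigma^\pm-\Sigma_0^\pm)(t,r)\|_\pm\,dr\le C\e\int_0^t\big(\br{t-r}^{-3/2}\Delta(t)+\Delta(t)^3\big)\,dr\le C\e\Delta(t),
\]
because $t\Delta(t)^2\le T_0$. By \eqref{norms}, $\|(\cK^\pm-\cK_0^\pm)(t,s)\|_\pm\le C\e\Delta(t)$ for $s\le t$. Together with the errors computed above, this yields
\[
\Delta(t)\le C\e+C\e\int_0^t\Delta(r)\,dr .
\]
Thus $\Delta(t)\le C\e e^{CT_0}$. For small $\e$ the threshold $\e^{1/2}$ is never reached, and the three bounds follow.
\end{proof}

\subsection{Proof of Theorem \ref{thm:kin}}

By Proposition \ref{prop:KB} and \eqref{norms}, Theorem \ref{thm:N} applies with $t_*=T_0/\e$. For $a\in\cS^+$ and $t=T/\e$, a Riemann sum gives
\[
\e^3\tr\big(\Op a\;G^-(t,t)\big)=\e^3\tr\Op(af(T))+O(\e)=(a,f(T))+O(\e).
\]
Now \eqref{kin1} follows from \eqref{N1}.

For \eqref{kin2} we must exclude a loss of energy to high momenta. By \eqref{N2} and Proposition \ref{prop:KB}, the limit of $\e^3N^{-1}\EE\Tr\gamma_tV$ is $O(\e)$. Since $H$ and $\mathcal N$ are conserved,
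\[
\lim_{N\to\infty}\EE\Tr\gamma_tO(\br v^2)=\e^3\tr D\varrho+O(\e)=(\br v^2,f_0)+O(\e).
\]
The Boltzmann equation conserves $(\br v^2,f)$. Let $0\le\chi(v)\le1$ be smooth and compactly supported, and equal to one for $|v|\le K$. Apply \eqref{kin1} with $a=\chi^2\br v^2$ and subtract. We find that the mean of the nonnegative observable $O((1-\chi^2)\br v^2)$ converges to $((1-\chi^2)\br v^2,f(T))$ as $N\to\infty$ and $\e\to0$. This tends to zero as $K\to\infty$, uniformly in $T$.

For a real polynomial symbol of degree at most two, $D^{-1/2}(\Op a)D^{-1/2}$ is bounded. So for $0<\delta<1$,
\[
\pm\big(\Op a-\chi(p)(\Op a)\chi(p)\big)\le C\delta D+C\delta^{-1}(1-\chi(p)^2)D .
\]
Also $\chi(p)(\Op a)\chi(p)=\Op(a\chi^2)+O(\e)$ in norm for fixed $\chi$. We apply \eqref{kin1} to $a\chi^2$, let $K\to\infty$, and then let $\delta\to0$. \qed

\section{Relative entropy estimate}\label{sec:H}

Let $M$ be as in Assumption III, and let $f$ solve \eqref{UU} with $f(0)=M(0)$.

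\begin{proposition}\label{prop:H}
As $\kappa\to0$, $\ \sup_{T\le T_0}\iint\br v^2|f-M|\,dX\,dv\to0$.
\end{proposition}

\subsection{Entropy identity}

Put $s(f)=f\log f+(1-f)\log(1-f)$, and
\[
h=s(f)-s(M)+k(f-M)\ge2(f-M)^2,\qquad\cH(f)=\int h\,dv .
\]
Let $dm=(2\pi)^{-5}\hat W(q)^2\delta(q\cdot(v-u+q))\,dv\,du\,dq$ be the collision measure, and put
\[
A^\pm=f^\pm(v+q)f^\pm(u-q)f^\mp(v)f^\mp(u),\qquad\cD(f)=\int(A^+-A^-)^2\,dm .
\]
For fixed $\kappa$ the rates $\nu^\pm$ are bounded. Hence $|\log f^\pm|$ grows at most quadratically in $v$, which justifies the following computations. The usual symmetrization gives
\[
\int s'(f)Q(f)\,dv=-\frac14\int(A^+-A^-)\log\frac{A^+}{A^-}\,dm\le-\frac14\cD(f),
\]
and $\int kQ(f)\,dv=0$. Since $s'(M)=-k$, it follows that
\begin{equation}\label{dH}
\frac d{dT}\int\beta^{-1}\cH(f)\,dX\le-\frac c\kappa\int\cD(f)\,dX+\iint\xi\,dv\,dX,
\end{equation}
where $\xi$ can be written in two ways:
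\begin{align}
\xi&=(\cT\beta^{-1})\,h+\beta^{-1}(\cT k)(f-M)\label{xi1}\\
&=(\cT\beta^{-1})\big(s(f)-s(M)\big)+\cT(k/\beta)\,(f-M).\label{xi2}
\end{align}
The polynomial $\cT k$ is cubic in $v$, but $\cT(k/\beta)$ is only quadratic.

\subsection{States with small dissipation}

We use the following theorem of Lu \cite{Lu}. {\em Let $0\le f\le1$ on $\RR^3$ have positive mass and finite energy, and suppose that $A^+=A^-$ for almost every collision. Then $f$ is a Fermi--Dirac distribution or the indicator function of a ball.} Since $\hat W\ne0$ almost everywhere, the condition on collisions is equivalent to $\cD(f)=0$.

\begin{lemma}\label{lem:closed}
If $0\le f_n\le1$, $f_n\to f$ weak-$*$ in $L^\infty(\RR^3)$, and $\cD(f_n)\to0$, then $\cD(f)=0$.
\end{lemma}

\begin{proof}
It suffices to show that the integral of $A^+-A^-$ against $\chi\,dm$ passes to the limit, for continuous $\chi(v,u,q)$ compactly supported in $q\ne0$. The quartic terms of $A^+-A^-$ cancel. In each remaining monomial, one of the pairs $\{v,v+q\}$, $\{u,u-q\}$ contributes exactly one factor. By the symmetries of $m$ we may assume that this factor is $f_n(u)$. By uniform approximation we may take $\chi=\chi_1(v,q)\chi_2(u)$.

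The integral over $u$ is then $|q|^{-1}$ times the Radon transform of $\chi_2f_n$, at the plane with normal $q$ through $v+q$. The Fourier transforms of $\chi_2f_n$ converge locally uniformly and are bounded in $L^2(\RR^3)$. By the Fourier slice theorem, the Radon transforms converge strongly in $L^2(S^2\times\RR)$. They therefore converge locally in $L^2(dv\,dq)$ for $q\ne0$. The other factor is $f_n(v)$, $f_n(v+q)$ or their product, and it converges weak-$*$ as a function of $(v,q)$.
\end{proof}

\begin{lemma}\label{lem:xi}
For every $K\ge1$ there is a constant $C_K$ such that, for all $(T,X)$ and all $0\le f\le1$ of finite energy,
\[
\int\xi\,dv\le CK\,\cH(f)+Ce^{-cK^2}+C_K\,\cD(f).
\]
The constants $C$ and $c$ do not depend on $K$.
\end{lemma}

\begin{proof}
The entropy inequality for a Bernoulli variable gives, for every real $y$,
\[
yf\le h+Me^y,\qquad|s(f)|\le yf+e^{-y}.
\]
The first inequality, with $y$ a small multiple of $|v|^2$, yields
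\begin{equation}\label{tail}
\int_{|v|>K}|v|^2f\,dv\le C\cH+Ce^{-cK^2},\qquad\int\br v^2f\,dv\le C(1+\cH).
\end{equation}
For $|v|>K$ we use \eqref{xi2} and the second inequality with $y=K|v|$. By \eqref{tail}, this region contributes at most $CK\cH+Ce^{-cK^2}$. For $|v|\le K$ we use \eqref{xi1}, whose first term contributes at most $CK\cH$. It remains to bound
\[
\ell(f)=\beta^{-1}\int_{|v|\le K}(\cT k)(f-M)\,dv .
\]

Fix a small constant $h_0>0$. If $\cH\ge h_0$, then $|\ell|\le C_1K\cH$ by \eqref{tail}. Suppose next that $\cH\le h_0$ and $\cD(f)=0$. On the unit ball $M$ stays away from $0$ and $1$, and $|f-M|\le C\cH^{1/2}$ on at least half of that ball. So $f$ is not an indicator function. By Lu's theorem $f=(1+e^{k'})^{-1}$, where $k'$ is a linear combination of the $u^l$. The polynomial $k'-k$ is $O(\cH^{1/2})$ on half of the unit ball, and therefore its coefficients are $O(\cH^{1/2})$. Taylor's formula and the Euler equations \eqref{eulerM} give
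\[
\int(\cT k)(f-M)\,dv=\int(k'-k)\,\cT M\,dv+O(\cH)=O(\cH).
\]
Thus in this case $\ell\le C_1K\cH+C_1e^{-cK^2}$, after enlarging $C_1$ independently of $K$.

We claim that $\ell\le C_1K\cH+2C_1e^{-cK^2}+C_K\cD$ holds in general for some $C_K$. If not, choose $(T_n,X_n,f_n)$ violating it with $C_K=n$. Then $\cH(f_n)\le h_0$ and $\cD(f_n)\to0$. Pass to a subsequence along which $(T_n,X_n)$ converges and $f_n\to f$ weak-$*$. The functional $\ell$ is continuous and $\cH$ is lower semicontinuous. So the limit satisfies $\cH\le h_0$ and $\ell\ge C_1K\cH+2C_1e^{-cK^2}$. But $\cD(f)=0$ by Lemma \ref{lem:closed}, which contradicts the preceding paragraph.
\end{proof}

\subsection{Conclusion of the estimate and proof of the main theorem}\label{sec:end}

\begin{proof}[Proof of Proposition \ref{prop:H}]
Fix $K$. For small $\kappa$, the dissipation in \eqref{dH} absorbs the term $C_K\cD$ of Lemma \ref{lem:xi}. Gronwall's inequality gives
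\[
\limsup_{\kappa\to0}\ \sup_{T\le T_0}\int\cH(f)\,dX\le Ce^{CKT_0-cK^2}.
\]
The right side vanishes as $K\to\infty$. The proposition now follows from $h\ge2(f-M)^2$ and \eqref{tail}.
\end{proof}

A Gaussian tail beats the Gronwall factor in the same way in \cite{NY}. There the tail is assumed, while here it comes from the bound on $|s(f)|$.

\begin{proof}[Proof of Theorem \ref{thm:euler}]
By Lemma \ref{lem:fc}, $\omega_0$ satisfies the hypotheses of Theorem \ref{thm:kin} with $f_0=M(0)$. The convergence of the conserved quantities follows from \eqref{kin2} and Proposition \ref{prop:H}.

The von Neumann entropy of $\gamma_t$ is constant. Therefore
\[
\frac{\e^3}NS(\gamma_{T/\e}|\omega_T)=\mathcal F(T)-\mathcal F(0),
\]
where
\[
\mathcal F(T)=\Tr\gamma_{T/\e}O(k(T))+\e^3\tr\log\big(1+e^{-\Op k(T)}\big).
\]
By \eqref{kin2}, Proposition \ref{prop:H} and Lemma \ref{lem:fc}, $\EE\mathcal F(T)$ converges in the iterated limit, uniformly in $T$, to
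\[
(k,M)+\big(1,\log(1+e^{-k})\big)=-\big(1,s(M)\big).
\]
The time derivative of this quantity is $(k,\cT M)$, which vanishes by \eqref{eulerM}.
\end{proof}

\section{Smooth solutions of the kinetic equation}\label{sec:glob}

It remains to supply the solution $f$ used above. Here $\kappa$ is fixed.

\begin{proposition}\label{prop:glob}
For $f_0$ as in Theorem \ref{thm:kin}, equation \eqref{UU} has a unique solution in $C^1([0,\infty);\cS^-)$, and $0\le f\le1$.
\end{proposition}

\subsection{Local theory}

Put $b(q)=\kappa^{-1}(2\pi)^{-5}\hat W(q)^2$, and let a prime denote evaluation at $v+q$. Then $\kappa^{-1}Q(f)=\int\mathcal J\,dq$, where
\begin{gather*}
\mathcal J=a^+f'(1-f)-a^-f(1-f'),\qquad a^-(v,q)=a^+(v+q,-q),\\
a^+(v,q)=b(q)\int f(u-q)(1-f(u))\,\delta\big(q\cdot(v-u+q)\big)\,du .
\end{gather*}
Let $Z(T)$ be $3$ plus the supremum of the integrals of $f(T',X,\cdot)$ over all planes, all $X$ and all $T'\le T$. For $0\le f\le1$ we have
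\begin{equation}\label{rate}
0\le a^\pm\le Z\,\frac{b(q)}{|q|},\qquad\cT f\le Z\int\frac{b(q)}{|q|}f'\,dq .
\end{equation}

Choose $\alpha_0>0$ such that $e^{\alpha_0|v|}f_0$ and $e^{2\alpha_0|q|}b$ are bounded. Every monomial in $Q$ has a factor at $v$ or $v+q$ and a factor at $u$ or $u-q$. So $Q$ is a bounded polynomial map on $L^\infty$ with the weight $e^{\alpha_0|v|}$, or with the weight $\br v^m$, $m\ge3$. This gives a unique local solution. It takes values in $[0,1]$: if $f$ is truncated to $[0,1]$ inside $\nu^\pm$, the resulting equation preserves that interval.

By \eqref{rate}, the weighted norms stay finite as long as $Z$ does. The operators $\nabla_X$ and $\nabla_v+T\nabla_X$ commute with $\cT$ and act on $Q$ by the Leibniz rule. Each derivative of $f$ therefore solves a linear equation with bounded coefficients in the polynomially weighted spaces, with a source made of lower derivatives. Hence $f$ stays in $\cS^-$ as long as $Z$ is finite. We have to bound $Z$ on bounded time intervals.

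\subsection{A weighted $L^2$ estimate}

We combine Davies' exponential weights \cite{Dav} with a cancellation of the kind found in \cite{ADVW}. Put $Y(T)=1+\int_0^TZ$.

\begin{lemma}\label{lem:L2}
For $\alpha\in\RR^3$ with $|\alpha|\le\alpha_0/2$, we have $\|e^{\alpha\cdot v}f(T)\|_{L^2}\le Ce^{C|\alpha|^2Y(T)}$.
\end{lemma}

\begin{proof}
Let $a=(a^++a^-)/2$ and $d=a^+-a^-$. Under $(v,q)\mapsto(v+q,-q)$, the function $a$ is even, while $d$ and $\mathcal J$ are odd. With $z=v-u$,
\[
d=b(q)\int f(u)\big[\delta(q\cdot z)-\delta(q\cdot z+|q|^2)\big]\,du .
\]
Polar coordinates in $q$ give
\[
\int d\,dq=\int f(u)\frac{2\pi}{|z|}\int_{|z|}^\infty b(r)r\,dr\,du=O(1),\qquad
\Big|\int q\,d\,dq\Big|\le C\int\frac{f(u)}{|z|^2}\,du .
\]
Averaging over the planes through $v$ shows that $\int f(u)|z|^{-1}du\le CZ$. Splitting at $|z|=Z^{1/2}$ and using $f\le1$, we bound the last integral in the display by $CZ^{1/2}$. Let $w=e^{2\alpha\cdot v}$. Expanding $w'/w$ to second order, we obtain
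\begin{equation}\label{cancel}
\Big|\int(w\pm w')\,d\,dq\Big|\le C(1+|\alpha|^2Z)\,w .
\end{equation}

By symmetry,
\[
4\iint fw\,\mathcal J\,dq\,dv=\iint\big[(w+w')(f-f')+(w-w')(f+f')\big]\mathcal J\,dq\,dv .
\]
Put $\Theta_1=f^2/2-f^3/3$ and $\Theta_2=f^2(1-f)$. From $\mathcal J=-a(f-f')+\frac d2(f+f'-2ff')$ and $|d|\le2a$ we get
\begin{align*}
(f-f')\mathcal J&=-a(f-f')^2+\tfrac d3(f-f')^3+d(\Theta_1-\Theta_1')\\
&\le-\tfrac a3(f-f')^2+d(\Theta_1-\Theta_1'),\\
(f+f')\mathcal J&=d(\Theta_2+\Theta_2')+O\big(a|f-f'|(f+f')\big).
\end{align*}
By the Schwarz inequality, the error term is absorbed by the negative term. The cost is
\[
C\iint af^2\,\frac{(w-w')^2}{w+w'}\,dq\,dv\le C|\alpha|^2Z\int f^2w\,dv .
\]
In the terms containing $d$ we use the symmetry once more, and then \eqref{cancel} and $0\le\Theta_j\le f^2$. The result is
\[
\frac d{dT}\iint f^2w\,dX\,dv\le C(1+|\alpha|^2Z)\iint f^2w\,dX\,dv .\qedhere
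\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:glob}}

We pass from $L^2$ to $L^\infty$ by iterating Duhamel's formula twice, as in \cite{Guo}. Let $F=e^{\alpha\cdot v}f$, $b_1(q)=e^{\alpha_0|q|}b(q)/|q|$ and $Z=Z(T)$. By \eqref{rate},
\[
F(T,X,v)\le CZ+Z^2\int_0^T\!dT'\int_0^{T'}\!d\tau\iint b_1(q)b_1(q_1)\,F(T'-\tau,X'-\tau q,v+q+q_1)\,dq\,dq_1,
\]
where $X'=X-(T-T'+\tau)v$. The range $\tau\le cZ^{-2}$ contributes at most half the supremum of $F$ up to time $T$. In the remaining range we use the Schwarz inequality, noting that $e^{\alpha_0|q|/2}b_1\in L^2$. We integrate first over $q_1$, and then change variables from $q$ to $X'-\tau q$. This bounds the inner double integral by $C(1+\tau^{-3/2})\|F(T'-\tau)\|_{L^2}$. With Lemma \ref{lem:L2} we conclude that $\sup F\le CZ^5e^{C|\alpha|^2Y}$.

Choosing $\alpha$ parallel to $v$, we have for every $0<r\le\alpha_0/2$
\[
f\le\min\big(1,\exp(C\log Z+Cr^2Y-r|v|)\big).
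\]
Integration over a plane gives $Z\le C(r^{-2}\log^2Z+r^2Y^2)$. Take $r^2=\min(\alpha_0^2/4,\,Y^{-1}\log Z)$. Then $Z\le C(\log^2Z+Y\log Z)$, and hence
\[
\frac{dY}{dT}=Z\le CY\log(1+Y).
\]
This inequality excludes blow-up of $Y$, and so of $Z$, in finite time. \qed

\section{Appendix. Functions of the local Gibbs exponent}

\begin{proof}[Proof of Lemma \ref{lem:fc}]
The operator $A=\Op k$ is a self-adjoint second order differential operator. It is elliptic, and its coefficients have bounded derivatives, uniformly in $\e$. Choose $c_0$ with $A+c_0\ge1$ and $k+c_0\ge1$. Then $D^2(A+c_0)^{-2}$ is uniformly bounded. On $[1-c_0,\infty)$, the function $(y+c_0)^4\phi(y)$ agrees with a Schwartz function $\phi_1$. Multiplying out the Fourier series that define $\Op$, we find, for some fixed $m$,
\begin{align*}
(A+c_0)^2\,\Op\phi(k)\,(A+c_0)^2&=\Op\phi_1(k)+O(\e),\\
(A-z)\Op\big((k-z)^{-1}\big)&=1+O\big(\e(\br z/|{\rm Im}\,z|)^m\big).
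\end{align*}
The second relation and the Helffer--Sj\"ostrand formula \cite[Chapter 8]{DS} give $\phi_1(A)=\Op\phi_1(k)+O(\e)$. Subtracting the first relation, we obtain
\[
(A+c_0)^2\big(\phi(A)-\Op\phi(k)\big)(A+c_0)^2=O(\e).\qedhere
\]
\end{proof}

\end{document}
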